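\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{{\cal E}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cW}{{\cal W}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\dBL}{d_{\rm BL}}
\newcommand{\supp}{{\rm supp}\,}

\begin{document}

\begin{center}
\begin{Large}
On the infinite particle limit in interacting Lagrangian dynamics up to the collisional time scale
\end{Large}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
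\end{center}

\begin{abstract}
We study Lagrangian systems of $N$ particles with a smooth mean field interaction on time intervals that grow with $N$. Kinetic theory predicts that the collisionless description persists until times of order $N$. Suppose the particles suffer independent errors of size $N^{-K}$ per unit time, where $K$ is arbitrarily large. We show that the trajectories in any bounded region of phase space then remain conditionally independent, and obey the Casimir constraints of the Vlasov equation, up to time $N^{1-\eps}$. It follows that energy minimizing steady states survive up to this time for Newtonian particles in a potential well and for relativistic particles on a torus, and up to time $N^{2/3-\eps}$ for Newtonian particles on a torus. For analytic potentials and no errors at all, we obtain lifetimes that are explicit powers of $N$. Time discretized systems are also treated.
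\end{abstract}

\section{Introduction}

The motion of finitely many particles is given by the stationary points of an action functional, whereas a medium consisting of very many particles is described by a density. For particles that do not interact, Schmidt \cite{Schmidt} related the two descriptions by means of measures on the space of trajectories, and left interacting particles as the more interesting open case. If every pair interacts through a smooth potential of strength $1/N$, the limiting density solves the Vlasov equation. This goes back to Braun and Hepp \cite{BraunHepp} and Dobrushin \cite{Dobrushin}. A variational treatment is due to Gladbach and Kepka \cite{GladbachKepka}, and for recent progress on singular forces we refer to \cite{DuerinckxJabin,NamNguyen}.

These results concern bounded time intervals. For smooth forces the estimates grow exponentially in time and so reach times of order $\log N$. Near unstable equilibria nothing more is true, see Han-Kwan and Nguyen \cite{HanKwanNguyen}. Plasmas, star clusters and their simulations, however, are followed for much longer. According to kinetic theory \cite{Chandrasekhar,Lenard,Balescu}, the discreteness of the system becomes effective only at the \emph{collisional time}, which is of order $N$. Until then the particles should respect the constraints imposed by the Vlasov flow, which can stir the phase space density but cannot compress it \cite{LyndenBell}. In particular, a steady state that is stable by virtue of these constraints should survive, however far it is from thermal equilibrium.

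Rigorous results have remained far from this time scale. Caglioti and Rousset \cite{CagliotiRousset} proved that a class of stable steady states survives up to a small power of $N$, which is $N^{1/8}$ for the one dimensional cosine model. Duerinckx \cite{Duerinckx} and Duerinckx and Saint-Raymond \cite{DuerinckxSaintRaymond} identified the leading collisional correction, again on intervals much shorter than the collisional time. We know of no result for nonlinear dynamics away from thermal equilibrium that comes close to times of order $N$.

The aim of this paper is to reach the collisional time up to a factor $N^{\eps}$. The price is a perturbation of the dynamics: once per unit time every particle is displaced by an independent error of size $N^{-K}$. The exponent $K$ may be as large as we please, so the accumulated errors stay far below the statistical fluctuations $N^{-1/2}$. The results are of three kinds.

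Firstly, there is a propagation of chaos result for arbitrary bounded, compactly supported initial densities and interactions of any sign and size (Theorem \ref{theo:chaos}). Up to time $N^{1-\eps}$, and as long as they stay in a bounded region, the trajectories behave like independent orbits of a common random sequence of volume preserving maps.

Secondly, steady states that minimize the energy under the Vlasov constraints survive up to time $N^{1-\eps}$. We prove this for Newtonian particles in a potential well (Theorem \ref{theo:well}) and for relativistic particles on a torus (Corollary \ref{cor:ground}). The states may be inhomogeneous and their orbits may be chaotic. Landau damping is not used.

Thirdly, the dependence on the size of the errors is so weak that for analytic potentials they can be removed, at the cost of a smaller power of $N$ (Theorem \ref{theo:unperturbed}). For the cosine model this gives the exponent $2/7$.

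The mechanism is as follows. During one unit of time the particles act on each other only through a smooth field, whose effect can be specified to accuracy $N^{-K-1/2}$ by $N^{\eps}$ bits. The errors hide the remaining discrepancy. Given these bits, the particles are independent. Before the collisional time the total number of bits is $o(N)$, which is too little to bias $N$ independent samples. Related ideas are known in other fields. The time needed for stochastic cooling of a beam is proportional to $N$ divided by the bandwidth of the feedback \cite{vanderMeer}, and feedback can lower entropy only by the information it uses \cite{TouchetteLloyd}. Union bounds over short transcripts are a tool of adaptive data analysis \cite{Dwork}, and Gibbs measures of low complexity are close to mixtures of product measures \cite{Austin}. The passage from rearrangement constraints to stability is classical, see \cite{Gardner,LemouMehatsRaphael}.

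Several questions remain open. We do not reach the exponent $1$ for the unperturbed equations. For Newtonian particles on a torus we obtain only $N^{2/3-\eps}$, because we cannot exclude very fast particles. We treat neither singular interactions nor the collisional evolution itself, so the optimality of the exponent $1$ remains a prediction of kinetic theory.

Section \ref{section:systems} introduces the discrete and continuum systems. Section \ref{section:limits} contains the basic estimate and its application to periodic systems. Potential wells are studied in Section \ref{section:well}, unperturbed systems in Section \ref{section:unperturbed} and time discretized systems in Section \ref{section:numerics}.

\section{Lagrangian systems}\label{section:systems}

\subsection{Many particle systems}

Let $M$ be $\R^d$ or $\T^d = \R^d/\mathbb{Z}^d$, $d \ge 1$, and let $X = M \times \R^d$ be the phase space, with points $z = (x,p)$. The potentials $U, V \in C^\infty(M)$ are assumed to satisfy:
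\begin{enumerate}[(i)]
\item All derivatives of $U$ of order at least two are bounded.
\item $V$ is even and bounded together with all its derivatives.
\end{enumerate}
We call the potentials \emph{analytic} if in addition $\nabla U$ and $\nabla V$ extend holomorphically, with bounded first derivatives, to a strip $|{\rm Im}\, x| < r_0$. The action per particle is
$$ {\cal A}_N(\gamma) = \int \Big( \frac1N \sum_{i} \Big( \frac12 |\dot\gamma_i|^2 - U(\gamma_i) \Big) - \frac{1}{2N^2} \sum_{i,j} V(\gamma_i - \gamma_j) \Big) \, dt. $$
For a measure $\mu$ on $X$ write $V*\mu(x) = \int V(x-x')\, d\mu(x',p')$. The stationary points of ${\cal A}_N$ solve
\begin{equation}\label{eq:Newton}
 \dot x_i = \nabla\kappa(p_i), \qquad \dot p_i = -\nabla (U + V*\mu_N)(x_i), \qquad \mu_N = \frac1N \sum_{i=1}^N \delta_{z_i},
\end{equation}
with $\kappa(p) = \frac12|p|^2$. We call this the \emph{Newtonian} case. On the torus we also allow the \emph{relativistic} case $\kappa(p) = \sqrt{1+|p|^2}$. In both cases $\cE(\mu_N)$ is conserved, where
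$$ \cE(\mu) = \int (\kappa + U)\, d\mu + \frac12 \int V*\mu \, d\mu. $$

For $Z = (z_1,\ldots,z_N) \in X^N$ let $F_Z(t,x)$, $0 \le t \le 1$, be the force field $-\nabla(U + V*\mu_N(t))$ along the solution starting at $Z$. Let $T_Z : X \to X$ be the time one map of $\dot x = \nabla\kappa(p)$, $\dot p = F_Z(t,x)$. This is a volume preserving diffeomorphism. It does not depend on the ordering of the particles, and at time one the $i$-th particle is at $T_Z(z_i)$.

The \emph{dynamics with errors of size} $\sigma \ge 0$ follows \eqref{eq:Newton} on every interval $[n,n+1)$, and
\begin{equation}\label{eq:chain}
 z_i(n+1) = T_{Z(n)}(z_i(n)) + \sigma \xi_i(n), \qquad n = 0,1,\ldots
\end{equation}
The $\xi_i(n)$ are independent standard Gaussian vectors in $\R^{2d}$. The initial states $z_i(0)$ are independent of these and of each other, with a bounded and compactly supported probability density $f_0$. For $\sigma = 0$ this is the original system. Since $\PP(|\xi| > \sqrt N) \le 2^d e^{-N/4}$, for large $N$ the event
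\begin{equation}\label{eq:small-errors}
 |\xi_i(n)| \le \sqrt N \quad \text{for all } i \le N,\ n \le N
\end{equation}
has probability at least $1 - e^{-N/5}$. Constants $C$ never depend on $N$.

\subsection{Continuum systems}

The continuum counterpart of \eqref{eq:Newton} is the Vlasov equation
$$ \partial_t f + \nabla\kappa(p) \cdot \nabla_x f - \nabla(U + V*f) \cdot \nabla_p f = 0. $$
It conserves $\cE$ and the Casimir functionals $\int \Psi(f)$. Its solutions therefore stay in
$$ \cK(f_0) = \Big\{ g \in L^1(X) : g \ge 0, \ \int (g-\lambda)_+ \le \int (f_0-\lambda)_+ \text{ for all } \lambda \ge 0 \Big\}. $$

We identify densities with measures and use two distances. The bounded Lipschitz distance is $\dBL(\mu,\nu) = \sup \int \varphi \, d(\mu-\nu)$, taken over all $\varphi$ with $\|\varphi\|_{\rm Lip} := \sup|\varphi| + {\rm Lip}(\varphi) \le 1$. Next, fix $\varphi_1, \varphi_2, \ldots \in C_c(X)$ with $\|\varphi_j\|_{\rm Lip} \le 1$ whose span is dense in $C_0(X)$, and set
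$$ d_*(\mu,\nu) = \sup_{j \ge 1} \frac1j \Big| \int \varphi_j \, d(\mu-\nu) \Big|. $$
Then $d_* \le \dBL$, and $d_*$ metrizes weak* convergence on the compact space of measures of mass at most one. On tight families the two distances induce the same topology.

\begin{lemma}\label{lemma:basic}
\begin{enumerate}[(i)]
\item $\cK(f_0)$ is compact with respect to $d_*$. It is invariant under composition with volume preserving bijections, convolution with probability measures and multiplication by indicator functions.
\item Let $y_1,\ldots,y_N$ be independent and identically distributed in $X \cup \{\dagger\}$, and let $g$ be the restriction of their law to $X$. Then for $r > 0$
$$ \PP\Big( d_*\Big( \frac1N \sum_{y_i \ne \dagger} \delta_{y_i}, g \Big) > r \Big) \le 3 e^{-Nr^2/2}. $$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Elements of $\cK(f_0)$ have mass at most one and are bounded by $\|f_0\|_\infty$, so weak* limits have densities. The functional $\int (g-\lambda)_+$ is the supremum of $\int \varphi\,(g-\lambda)$ over $\varphi \in C_c(X;[0,1])$ and hence lower semicontinuous. This gives compactness. Invariance under convolution is Jensen's inequality, and the other two invariances are clear.

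(ii) We may assume $a = Nr^2/2 \ge 1$. By Hoeffding's inequality the probability is at most $\sum_j 2e^{-aj^2} \le 3e^{-a}$.
\end{proof}

The steady states of interest to us minimize $\cE$ within their own class $\cK$. The following standard construction gives many of them.

\begin{ex}
Let $\phi : \R \to [0,\infty)$ be continuous, strictly decreasing on $(-\infty,0]$ and zero on $[0,\infty)$. Let $D \subset X$, and suppose that the bounded, compactly supported probability density $f_*$ satisfies
$$ f_* = \phi(e) 1_D, \qquad e = \kappa + \Phi, \qquad \Phi = U + V*f_*. $$
One may prescribe $\Phi$ and $\phi$ and then define $U$ by the last equation. For $g \in \cK(f_*)$ vanishing outside $D$,
$$ \cE(g) - \cE(f_*) = \int e\,(g-f_*) + \frac12 \int V*(g-f_*)\,(g-f_*). $$
Let $\Psi$ be the primitive of $-\phi^{-1}$ on $[0,\|f_*\|_\infty]$ with $\Psi(0) = 0$. It is strictly convex and a superposition of the functions $(\cdot - \lambda)_+$, so $\int \Psi(g) \le \int \Psi(f_*)$. On $D$ we have $e\,(g-f_*) \ge \Psi(f_*) - \Psi(g)$, with equality only where $g = f_*$. Hence, if $V$ is positive definite, $f_*$ is the only minimizer of $\cE$ among such $g$.
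\end{ex}

\section{Convergence to the infinite particle system}\label{section:limits}

\subsection{Conditional independence of the trajectories}

Fix a Borel set $\Omega \subset X$ containing $\supp f_0$. Particle $i$ is \emph{alive} at time $n$ if $z_i(k) \in \Omega$ for $k = 0,\ldots,n$. We set $y_i(n) = z_i(n)$ if it is alive and $y_i(n) = \dagger$ otherwise, and
$$ \mu_N^\Omega(n) = \frac1N \sum_{y_i(n) \ne \dagger} \delta_{y_i(n)}. $$
This is only bookkeeping: particles that have left $\Omega$ continue to move and to act on the others.

Let $w = (w_0,\ldots,w_{n-1})$ be a sequence of volume preserving bijections of $X$. Consider a single particle that starts with density $f_0$, moves by $y(k+1) = w_k(y(k)) + \sigma\xi(k)$, and is sent to $\dagger$ on leaving $\Omega$. We denote by $q_w$ the law of its path $(y(0),\ldots,y(n))$ and by $g_w$ its density on $X$ at time $n$. By Lemma \ref{lemma:basic}(i),
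\begin{equation}\label{eq:gw}
 g_w \in \cK(f_0), \qquad g_w = 0 \text{ outside } \Omega.
\end{equation}

\subsubsection*{Statement of the main result}

\begin{theo}\label{theo:chaos}
Let $\Omega$ be bounded, $K > 0$, $0 < \eps < 1$ and $N^{-K} \le \sigma \le 1$. For large $N$ there are random volume preserving maps $\bw_0, \bw_1, \ldots$, with $\bw_k$ a function of $Z(k)$, for which the following holds. Write $\bw = (\bw_0,\ldots,\bw_{n-1})$ and $y_i = (y_i(0),\ldots,y_i(n))$.
\begin{enumerate}[(i)]
\item For all $n \le N^{1-\eps}$ and $1 \le l \le N$,
$$ \EE \big\| {\rm Law}(y_1,\ldots,y_l \mid \bw) - q_{\bw}^{\otimes l} \big\|_{\rm TV} \le \sqrt l \, N^{-\eps/4}. $$
\item With probability at least $1 - \exp(-\frac18 N^{1-\eps/2})$, for all $n \le N^{1-\eps}$,
$$ d_*\big( \mu_N^\Omega(n), \cK(f_0) \big) \le d_*\big( \mu_N^\Omega(n), g_{\bw} \big) \le N^{-\eps/4}. $$
\end{enumerate}
\end{theo}

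\subsubsection*{Proof of Theorem \ref{theo:chaos}}

Let $\sigma > 0$ and let $G \subset X^N$ be a closed symmetric set. A \emph{code} for $(\Omega,G)$ is a finite set $\cW$ of volume preserving bijections of $X$, together with a symmetric measurable map $X^N \ni Z \mapsto w_Z \in \cW$, such that
$$ |T_Z(z) - w_Z(z)| \le \delta := \sigma/\sqrt N \qquad \text{for all } Z \in G,\ z \in \Omega. $$
Its \emph{length} is $\Lambda = 1 + \log \#\cW$. Given a code, we put $\bw_k = w_{Z(k)}$.

\begin{prop}\label{prop:key}
For every code, every $n$ and every $r > 0$,
\begin{equation}\label{eq:key}
 \PP\Big( Z(k) \in G \text{ for all } k < n \ \text{ and } \ d_*(\mu_N^\Omega(n), g_{\bw}) > r \Big) \le 2 \exp\Big( n\Lambda - \frac{Nr^2}{4} \Big).
\end{equation}
If $G = X^N$, then also
\begin{equation}\label{eq:TV}
 \EE \big\| {\rm Law}(y_1,\ldots,y_l \mid \bw) - q_{\bw}^{\otimes l} \big\|_{\rm TV} \le \sqrt{l n \Lambda / N}.
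\end{equation}
\end{prop}

\begin{proof}
Fix $w \in \cW^n$. For a path $Z(0),\ldots,Z(k)$ define
$$ m_i(k) = \begin{cases} w_k(z_i(k)) & \text{if $i$ is alive at time } k, \\ T_{Z(k)}(z_i(k)) & \text{otherwise.} \end{cases} $$
Let $Q_w$ be the law of the process $z_i(k+1) = m_i(k) + \sigma\xi_i(k)$ with initial law $f_0^{\otimes N}$. In this process the path $y_i$ is a function of $z_i(0)$ and $\xi_i$ alone. So under $Q_w$ the $y_i$ are independent with law $q_w$.

Set $\Delta_i(k) = T_{Z(k)}(z_i(k)) - m_i(k)$ if $Z(k) \in G$ and $w_{Z(k)} = w_k$, and $\Delta_i(k) = 0$ otherwise. (On the torus we take a shortest representative of the difference.) Then $\Delta_i(k)$ depends only on the path up to time $k$, and
\begin{equation}\label{eq:Delta}
 \sum_{i=1}^N |\Delta_i(k)|^2 \le N\delta^2 = \sigma^2.
\end{equation}
Let $P_w$ be the law of the process $z_i(k+1) = m_i(k) + \Delta_i(k) + \sigma\xi_i(k)$. As long as $Z(k) \in G$ and $w_{Z(k)} = w_k$, its transitions are those of \eqref{eq:chain}. Hence for every set $A$ of paths
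$$ \PP\big( A,\ \bw = w,\ Z(k) \in G \text{ for all } k < n \big) \le P_w(A). $$
The process $P_w$ arises from $Q_w$ by an adapted shift of the Gaussian variables. Thus $P_w(A) = \EE_{Q_w}[L 1_A]$ with
$$ L = \exp \sum_{k<n} \sum_i \Big( \frac{\Delta_i(k) \cdot \xi_i(k)}{\sigma} - \frac{|\Delta_i(k)|^2}{2\sigma^2} \Big). $$
Integrating out the variables $\xi(k)$ one time step after the other, starting with the last, and using \eqref{eq:Delta}, we obtain $\EE_{Q_w} L^2 \le e^n$. Therefore $P_w(A) \le e^{n/2} Q_w(A)^{1/2}$. For $A = \{ d_*(\mu_N^\Omega(n), g_w) > r \}$, Lemma \ref{lemma:basic}(ii) gives $Q_w(A) \le 3e^{-Nr^2/2}$. Summing over $w \in \cW^n$ proves \eqref{eq:key}.

Now let $G = X^N$. We compare the joint law of $(\bw, Z(0),\ldots,Z(n))$ with the law $Q$ under which $w$ is uniform on $\cW^n$ and the path has law $Q_w$. Reveal the variables in the order $Z(0), \bw_0, Z(1), \bw_1, \ldots$ and apply the chain rule for the relative entropy $H$. Each $\bw_k$ contributes $\log\#\cW$. Each $Z(k+1)$ contributes at most $\frac12$ by \eqref{eq:Delta}. So the relative entropy with respect to $Q$ is at most $n\Lambda$. Passing to the image $(\bw,y_1,\ldots,y_N)$ and using the chain rule once more, we get
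$$ \EE\, H\big( {\rm Law}(y_1,\ldots,y_N \mid \bw) \,\big|\, q_{\bw}^{\otimes N} \big) \le n\Lambda. $$
Given $\bw$, the $y_i$ are exchangeable. Relative entropy with respect to a product measure is superadditive, so the corresponding expectation for $l$ particles is at most $n\Lambda/\lfloor N/l \rfloor \le 2ln\Lambda/N$. The inequalities of Pinsker and Jensen yield \eqref{eq:TV}.
\end{proof}

To construct short codes we use the following estimates of Kolmogorov and Tikhomirov \cite{KolmogorovTikhomirov}. Let $Q \subset \R^s$ be a compact cube and $0 < \delta \le \frac12$. A bounded subset of $C^m(Q)$ can be covered by $\exp(C\delta^{-s/m})$ balls of radius $\delta$ in the supremum norm. A set of functions with uniformly bounded holomorphic extensions to a fixed complex neighborhood of $Q$ can be covered by $\exp(C|\log\delta|^{s+1})$ such balls.

For an integer $R \ge 1$ let $G_R$ be the set of configurations in which all speeds $|\nabla\kappa(p_i)|$ are at most $R$.

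\begin{lemma}\label{lemma:codes}
Let $\alpha > 0$ and $0 < \delta \le \frac12$.
\begin{enumerate}[(i)]
\item If $\Omega$ is bounded, there is a code for $(\Omega,X^N)$ with $\Lambda \le C_\alpha \delta^{-\alpha}$. In the Newtonian case with analytic potentials one can achieve $\Lambda \le C|\log\delta|^{2d+1}$.
\item If $M = \T^d$, there is a code for $(X,G_R)$ with $\Lambda \le C_\alpha R\, \delta^{-\alpha}$. In the Newtonian case with analytic potentials one can achieve $\Lambda \le CR|\log\delta|^{d+2}$, and $\Lambda \le CR|\log\delta|^2$ if moreover $V$ is a trigonometric polynomial.
\end{enumerate}
The constants do not depend on $N$, $R$ or $\delta$.
\end{lemma}

\begin{proof}
(i) The spatial derivatives of $F_Z$ of every positive order are bounded uniformly in $t$, $Z$ and $N$, and $|F_Z(t,x)| \le C(1+|x|)$. So the maps $T_Z$, lifted to $\R^{2d}$ in the periodic case, form a bounded subset of $C^m(Q)$ for every $m$, where $Q$ is a cube containing $\Omega$. No regularity in time is needed for this.

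In the analytic case $F_Z(t,\cdot)$ is holomorphic and uniformly Lipschitz on the strip, and real on the real axis. By Gronwall's inequality the imaginary part of a solution grows at most by a fixed factor in unit time. Hence the $T_Z$ have uniformly bounded holomorphic extensions to a fixed neighborhood of $Q$.

In either case, cover the set of all $T_Z|_Q$ by balls of radius $\delta/2$. From each ball that meets this set choose one map $T_Z$, and let $\cW$ consist of the chosen maps. Let $w_Z$ be the first element of $\cW$ within distance $\delta$ of $T_Z$ on $Q$. This choice is measurable, because $Z \mapsto T_Z|_Q$ is continuous. Taking $m \ge 2d/\alpha$ gives the claim.

(ii) In the Newtonian case put $\tau = Rt$ and $u_i = p_i/R$. Then \eqref{eq:Newton} becomes
$$ \frac{dx_i}{d\tau} = u_i, \qquad \frac{du_i}{d\tau} = -\frac{1}{R^2} \Big( \nabla U(x_i) + \frac1N \sum_j \nabla V(x_i - x_j) \Big). $$
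For $Z \in G_R$ the $u_i$ are bounded on $0 \le \tau \le R$. Differentiating the equations, we find by induction that all $\tau$-derivatives of the $x_i$ of positive order are bounded uniformly in $i$, $Z$, $N$ and $R$. In the relativistic case $G_R = X^N$, so it suffices to take $R = 1$, and the same induction applies since all derivatives of $\kappa$ of positive order are bounded.

Thus the $R$ functions $(\tau,x) \mapsto F_Z((j+\tau)/R, x)$, $0 \le j < R$, lie in a fixed bounded subset of $C^m([0,1] \times \T^d)$. Consequently $\{F_Z : Z \in G_R\}$ can be covered by $\exp(CR\,\delta^{-(d+1)/m})$ balls of radius $\delta$ in the supremum norm.

In the analytic case the rescaled system is holomorphic, bounded and Lipschitz, uniformly in $N$ and $R$, on a complex neighborhood of the solution whose radius in the maximum norm is fixed. Picard iteration extends the solution to complex discs of fixed radius around each $\tau \in [0,R]$. So the above $R$ functions have uniformly bounded holomorphic extensions, and the second covering estimate applies with $s = d+1$. If $V$ is a trigonometric polynomial, we apply it with $s = 1$ to the finitely many Fourier coefficients of $F_Z + \nabla U$.

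Finally, Gronwall's inequality gives $\sup_X |T_Z - T_{Z'}| \le C \sup |F_Z - F_{Z'}|$. We replace $\delta$ by $\delta/C$ and choose the code as in (i), letting $w_Z$ be constant outside $G_R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:chaos}]
We have $\delta \ge N^{-K-1/2}$. So for large $N$, Lemma \ref{lemma:codes}(i) with small $\alpha$ provides a code with $\Lambda \le N^{\eps/4}$, and $n\Lambda \le N^{1-3\eps/4}$ for $n \le N^{1-\eps}$. Now (i) follows from \eqref{eq:TV}. Part (ii) follows from \eqref{eq:gw} and from \eqref{eq:key} with $r = N^{-\eps/4}$, summed over $n$.
\end{proof}

\subsection{Periodic systems}

Let $M = \T^d$. The states compatible with all the constraints of the Vlasov flow form the set
$$ \cC(f_0) = \Big\{ g \in \cK(f_0) : \int g = 1,\ \cE(g) \le \cE(f_0) \Big\}. $$

\subsubsection*{Statement of the main results}

\begin{theo}\label{theo:torus}
Let $K \ge 3$, $\eps > 0$ and $N^{-K} \le \sigma \le N^{-3}$. Put $t_N = N^{1-\eps}$ in the relativistic case and $t_N = N^{2/3-\eps}$ in the Newtonian case. For every $\eta > 0$ there is $c > 0$ such that for large $N$
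\begin{equation}\label{eq:torus}
 \PP\Big( \sup_{0 \le t \le t_N} \dBL\big( \mu_N(t), \cC(f_0) \big) > \eta \Big) \le e^{-cN}.
\end{equation}
\end{theo}

If $f_0$ minimizes $\cE$ among the probability densities in $\cK(f_0)$, then $\cC(f_0)$ is the set of all minimizers. A unique minimizer is a steady solution of the Vlasov equation, because the Vlasov flow preserves $\cC(f_0)$. This gives the following convergence result.

\begin{cor}\label{cor:ground}
Suppose $f_0$ is the only minimizer of $\cE$ among the probability densities in $\cK(f_0)$. Then in the situation of Theorem \ref{theo:torus}
$$ \PP\Big( \sup_{0 \le t \le t_N} \dBL( \mu_N(t), f_0 ) > \eta \Big) \le e^{-cN}. $$
\end{cor}

This applies in particular to all the states in the Example with $D = X$ and $V$ positive definite.

\subsubsection*{Proof of Theorem \ref{theo:torus}}

We isolate the part of the argument that will be used again in Section \ref{section:unperturbed}.

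\begin{lemma}\label{lemma:torus}
There is a constant $C_0$ with the following property. Let $0 < \sigma \le N^{-3}$ and $1 \le t_N \le N$. Put $R = 1$ in the relativistic case and $R = \lceil C_0 \sqrt{t_N} \rceil$ in the Newtonian case. If there are codes for $(X,G_R)$ with $t_N\Lambda = o(N)$, then \eqref{eq:torus} holds.
\end{lemma}

\begin{proof}
We begin with a compactness statement. For every $\eta > 0$ there is $\eta' > 0$ such that all probability measures $\mu$ satisfy
\begin{equation}\label{eq:compact}
 d_*(\mu,\cK(f_0)) \le \eta', \quad \cE(\mu) \le \cE(f_0) + \eta' \quad \Longrightarrow \quad \dBL(\mu,\cC(f_0)) \le \eta.
\end{equation}
Indeed, a sequence of counterexamples with $\eta' \to 0$ has bounded kinetic energy and so is tight. Any limit point is a probability density in $\cK(f_0)$ by Lemma \ref{lemma:basic}(i). It belongs to $\cC(f_0)$ because $\cE$ is lower semicontinuous, and this is a contradiction.

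Assume now that \eqref{eq:small-errors} holds, so that every error is at most $b = N^{-5/2}$. The force is bounded, hence $|p_i(t)| \le CN$ for $t \le t_N$. Each jump therefore changes $\cE(\mu_N)$ by at most $CNb$, and
\begin{equation}\label{eq:drift}
 \cE(\mu_N(t)) \le \cE(\mu_N(0)) + CN^{-1/2} \qquad \text{for } t \le t_N.
\end{equation}
In the Newtonian case this implies $\int |p|^2 \, d\mu_N(t) \le C$. Between the jumps,
$$ \Big| \frac{d}{dt} \Big( \frac12 |p_i|^2 + U(x_i) + V*\mu_N(x_i) \Big) \Big| = \Big| \frac1N \sum_j \nabla V(x_i - x_j) \cdot p_j \Big| \le C, $$
and at a jump the bracket on the left changes by at most $CNb$. So $|p_i(t)| \le C_0\sqrt{t_N}$. In both cases, then, $Z(n) \in G_R$ for all $n \le t_N$.

Fix $r > 0$. By \eqref{eq:key}, \eqref{eq:gw} and $t_N\Lambda = o(N)$, outside an event of probability $e^{-cN}$ we have
$$ d_*(\mu_N(n), \cK(f_0)) \le r \qquad \text{for all integers } n \le t_N. $$
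The functional $\cE$ is continuous on measures carried by $\supp f_0$. So by Lemma \ref{lemma:basic}(ii) and \eqref{eq:drift} we may also assume $\cE(\mu_N(t)) \le \cE(f_0) + r$ for $t \le t_N$.

By \eqref{eq:compact} there are $g_n \in \cC(f_0)$ with $\dBL(\mu_N(n),g_n) \le \omega(r)$, where $\omega(r) \to 0$ as $r \to 0$. For $t \in [n,n+1)$, the measure $\mu_N(t)$ is the image of $\mu_N(n)$ under a volume preserving diffeomorphism with Lipschitz constant at most $C$. The image of $g_n$ under this map lies in $\cK(f_0)$, so $d_*(\mu_N(t),\cK(f_0)) \le C\omega(r)$. If $r$ is small enough, a second application of \eqref{eq:compact} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:torus}]
We may assume $\eps < \frac23$. Lemma \ref{lemma:codes}(ii) gives codes with $\Lambda \le CRN^{\eps/2}$. Hence $t_N\Lambda \le CN^{1-\eps/2}$ in the relativistic case, and $t_N\Lambda \le Ct_N^{3/2} N^{\eps/2} = CN^{1-\eps}$ in the Newtonian case. Now apply Lemma \ref{lemma:torus}.
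\end{proof}

\section{Systems in a potential well}\label{section:well}

For Newtonian particles on the torus, the loss in the exponent comes from fast particles, which could make the field oscillate rapidly in time. In a potential well of finite depth fast particles escape, as they do from a trap or from a star cluster in a tidal field. In this situation we reach the collisional time for Newton's equations. The escaped particles remain part of the system.

Let $M = \R^d$ and $\kappa(p) = \frac12|p|^2$. We make the following assumptions.
\begin{itemize}
\item[(W1)] Decay: $|\nabla V(x)| + |\nabla^2 V(x)| \le C/(1+|x|)$.
\item[(W2)] Steady state: $f_* = \phi(e) 1_{\{|x| < \rho\}}$ is a probability density, where $e = \frac12|p|^2 + \Phi(x)$ and $\Phi = U + V*f_*$, and $\phi$ is continuous and vanishes on $[0,\infty)$.
\item[(W3)] Well: $\Phi > 0$ on the sphere $|x| = \rho$, and $-x \cdot \nabla\Phi(x) \ge c_0|x|$ for $|x| \ge \rho$, with some $c_0 > 0$.
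\item[(W4)] Stability: $f_*$ is the only minimizer of $\cE$ among the $g \in \cK(f_*)$ that vanish for $|x| > \rho$.
\end{itemize}
The support of $f_*$ is then a compact subset of $\{|x| < \rho\}$. Assumption (W1) admits the softened Coulomb and Newton potentials $\pm(a^2 + |x|^2)^{-1/2}$. By the Example, (W4) is automatic if $V$ is positive definite and $\phi$ is strictly decreasing on $(-\infty,0]$. The theorem itself requires no sign of $V$.

\subsubsection*{Statement of the main result}

\begin{theo}\label{theo:well}
Assume (W1)--(W4) and let $f_0 = f_*$. Let $K \ge 3$, $\eps > 0$, $N^{-K} \le \sigma \le N^{-3}$ and $t_N = N^{1-\eps}$. For every $\eta > 0$ there is $c > 0$ such that for large $N$
\begin{equation}\label{eq:well}
 \PP\Big( \sup_{0 \le t \le t_N} \dBL( \mu_N(t), f_* ) > \eta \Big) \le e^{-cN}.
\end{equation}
\end{theo}

In particular, up to time $N^{1-\eps}$ the system neither thermalizes nor loses a positive fraction of its mass.

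\subsubsection*{Proof of Theorem \ref{theo:well}}

We take $\Omega = \{ |x| < \rho,\ |p| < P \}$, where $P > 2\rho + \max_{|x| \le \rho} |\nabla\Phi| + 1$ is so large that $\supp f_* \subset \Omega$. Lemma \ref{lemma:codes}(i) gives codes with $\Lambda \le N^{\eps/2}$, so the theorem is a consequence of the following lemma.

\begin{lemma}\label{lemma:well}
Assume (W1)--(W4) and $f_0 = f_*$. Let $0 < \sigma \le N^{-3}$ and $1 \le t_N \le N$. If there are codes for $(\Omega,X^N)$ with $t_N\Lambda = o(N)$, then \eqref{eq:well} holds.
\end{lemma}

\begin{proof}
The constants $C$ in this proof do not depend on $\eta$. It suffices to consider small $\eta$ and to prove \eqref{eq:well} with $C\eta$ in place of $\eta$.

Let $\cK_\Omega$ be the compact set of all $g \in \cK(f_*)$ that vanish outside $\overline\Omega$. The measures of mass at most one on $\overline\Omega$ form a compact set, on which $\cE$ is continuous. So by (W4) there is $\eta' > 0$ such that every such measure $\nu$ satisfies
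\begin{equation}\label{eq:compact-well}
 d_*(\nu,\cK_\Omega) \le \eta', \quad \cE(\nu) \le \cE(f_*) + \eta' \quad \Longrightarrow \quad \dBL(\nu,f_*) \le \eta.
\end{equation}
By \eqref{eq:small-errors}, Lemma \ref{lemma:basic}(ii), \eqref{eq:gw} and \eqref{eq:key}, the following hold outside an event of probability $e^{-cN}$:
\begin{enumerate}[(a)]
\item All errors up to time $N$ are at most $b = N^{-5/2} \le \eta$.
\item $\dBL(\mu_N(0),f_*) \le \eta$ and $\cE(\mu_N(0)) \le \cE(f_*) + \eta'/2$.
\item $d_*(\mu_N^\Omega(n),\cK_\Omega) \le \eta'$ for all integers $n \le t_N$.
\end{enumerate}
From (a)--(c) we deduce by induction that
\begin{equation}\label{eq:induction}
 \dBL(\mu_N^\Omega(k), f_*) \le \eta \qquad \text{for all integers } k \le t_N.
\end{equation}
For $k = 0$ this is part of (b). Let $1 \le n \le t_N$ and suppose the inequality holds for all $k < n$.

\smallskip\noindent\emph{Step 1: The field stays close to that of $f_*$.} Fix $k < n$. For $t \in [k,k+1)$ write $\mu_N(t) = \nu(t) + \lambda(t)$, where $\nu(t)$ is carried by the particles alive at time $k$. The measures $\nu(t)$ are supported in a fixed compact set. Testing with the function $1$ shows that $\lambda(t)$ has mass at most $\eta$. All particles solve
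$$ \ddot x = -\nabla\Phi(x) + E(t,x), \qquad E = -\nabla V*(\mu_N - f_*), $$
and $\|E(t)\|_\infty \le C(\dBL(\nu(t),f_*) + \eta)$.

The flow of $\ddot x = -\nabla\Phi(x)$ is uniformly Lipschitz over unit times. It leaves $f_*$ invariant, since orbits with $e < 0$ cannot cross the sphere $|x| = \rho$. Comparing with this flow, we find
$$ \dBL(\nu(t),f_*) \le C\eta + C \int_k^t \|E(s)\|_\infty \, ds. $$
Gronwall's inequality gives
\begin{equation}\label{eq:field}
 \dBL(\nu(t),f_*) + \dBL(\mu_N(t),f_*) + \|E(t)\|_\infty \le C\eta.
\end{equation}

\smallskip\noindent\emph{Step 2: Particles that leave do not return.} We remove the jumps from the trajectory of a given particle. On $[k,k+1)$ add to $x_i(t)$ the cubic polynomial that vanishes together with its derivative at $k$, and whose value and derivative at $k+1$ are the two components of $\sigma\xi_i(k)$. The resulting curve $\gamma$ on $[0,n]$ is $C^1$ and piecewise $C^2$, and $(\gamma(k),\dot\gamma(k)) = z_i(k)$ at integer times. By (a) and \eqref{eq:field},
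$$ |\gamma - x_i| \le Cb, \qquad |\ddot\gamma + \nabla\Phi(\gamma)| \le C\eta. $$
If $\eta$ is small, (W3) implies $\frac{d^2}{dt^2}|\gamma| \ge \ddot\gamma \cdot \gamma/|\gamma| \ge c_0/2$ whenever $\gamma$ is in a neighborhood of $\{|x| \ge \rho\}$. So if $|\gamma|$ first reaches $\rho$ at time $t_0$, then
\begin{equation}\label{eq:escape}
 |\gamma(t)| \ge \rho + \frac{c_0}{4}(t-t_0)^2 \qquad \text{for } t_0 \le t \le n.
\end{equation}
On the other hand, if $|\gamma| < \rho$ on $[k,k+1]$, then the mean velocity on this interval is at most $2\rho$ in norm, and so $|\dot\gamma(k+1)| < P$. Thus the particle ceases to be alive at time $k+1$ exactly when $t_0 \in (k,k+1]$.

In that case $\dot\gamma$ is bounded on $[k,k+1]$, so $e(\gamma,\dot\gamma)$ changes there at a rate of at most $C\eta$. At time $t_0$ it is at least $e_1 := \min_{|x| = \rho} \Phi > 0$. Hence
\begin{equation}\label{eq:exit}
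 e(z_i(k+1)) \ge e_1 - C\eta.
\end{equation}

\smallskip\noindent\emph{Step 3: Energy balance.} Let $m$ be the mass of the particles that are not alive at time $n$. On $(k,k+1)$,
$$ \frac{d}{dt} \cE(\nu(t)) = -\int p \cdot (\nabla V*\lambda)(x) \, d\nu = -\int p \cdot (\nabla V*\lambda)(x) \, d(\nu - f_*), $$
because $f_*$ is even in $p$. By (W1), the function $(x,p) \mapsto p \cdot \nabla V(x-x')$ has Lipschitz norm at most $C/(1+|x'|)$ on a fixed compact set. So \eqref{eq:field} yields
$$ \Big| \frac{d}{dt} \cE(\nu(t)) \Big| \le \frac{C\eta}{N} \sum_{j \text{ not alive at } k} \frac{1}{1+|x_j(t)|}. $$
By \eqref{eq:escape}, the time integral of each summand is bounded by a constant. The total contribution of the intervals $(k,k+1)$, $k < n$, is therefore at most $C\eta m$.

At time $k+1$ the errors change the energy of $\nu$ by at most $Cb$. Let $\nu^+$ be the measure after the jump, so that $\dBL(\nu^+,f_*) \le C\eta$. Then $\mu_N^\Omega(k+1) = \nu^+ - \pi$, where $\pi$ is carried by the particles that cease to be alive at time $k+1$. These lie in $\{|x| \ge \rho\}$, at a positive distance from $\supp f_*$, so the mass $|\pi|$ is at most $C\eta$. With \eqref{eq:exit} we obtain
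\begin{align*}
 \cE(\nu^+ - \pi) - \cE(\nu^+)
 &= -\int \big( e + V*(\nu^+ - f_*) \big) \, d\pi + \frac12 \int V*\pi \, d\pi \\
 &\le -(e_1 - C\eta) |\pi|.
\end{align*}
Summing over $k < n$, for small $\eta$ and large $N$ we arrive at
$$ \cE(\mu_N^\Omega(n)) \le \cE(\mu_N(0)) + Cnb - (e_1 - C\eta) m \le \cE(f_*) + \eta'. $$
Together with (c) and \eqref{eq:compact-well}, this gives $\dBL(\mu_N^\Omega(n),f_*) \le \eta$ and proves \eqref{eq:induction}. Step 1 now applies to every $k \le t_N$, and \eqref{eq:field} is the assertion.
\end{proof}

\section{Unperturbed systems}\label{section:unperturbed}

For analytic potentials the length of the codes depends only logarithmically on $\sigma$. This allows us to use errors that are too small to have any visible effect on the individual trajectories.

\subsubsection*{Statement of the main result}

\begin{theo}\label{theo:unperturbed}
Consider the Newtonian case with analytic potentials and $\sigma = 0$.
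\begin{enumerate}[(i)]
\item The conclusions of Theorem \ref{theo:torus} and Corollary \ref{cor:ground} hold for $t_N = o(N^{2/(2d+7)})$. If $V$ is a trigonometric polynomial, they hold for $t_N = o(N^{2/7})$.
\item Under (W1)--(W4), the conclusion of Theorem \ref{theo:well} holds for $t_N = o(N^{1/(2d+2)})$.
\end{enumerate}
\end{theo}

\subsubsection*{Proof of Theorem \ref{theo:unperturbed}}

\begin{proof}
We may assume $\log N \le t_N \le N$. The right hand side of \eqref{eq:Newton} is Lipschitz in the norm $\max_i |z_i|$, with a constant $C_1$ independent of $N$. Starting from the same initial data, we also run the dynamics with errors of size
$$ \sigma' = N^{-3} e^{-C_1 t_N}. $$
On the event \eqref{eq:small-errors}, corresponding particles of the two systems stay within distance $t_N e^{C_1 t_N} \sigma' \sqrt N \le N^{-3/2}$ of each other up to time $t_N$. So it suffices to prove the assertions for the perturbed system.

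For that system $|\log\delta| \le Ct_N$. On the torus, Lemma \ref{lemma:codes}(ii) with $R \le C\sqrt{t_N}$ gives $t_N\Lambda \le Ct_N^{d+7/2}$, and $t_N\Lambda \le Ct_N^{7/2}$ if $V$ is a trigonometric polynomial. In the well, Lemma \ref{lemma:codes}(i) gives $t_N\Lambda \le Ct_N^{2d+2}$. In each case $t_N\Lambda = o(N)$, so Lemmas \ref{lemma:torus} and \ref{lemma:well} apply.
\end{proof}

\begin{rem}
Lemmas \ref{lemma:codes} and \ref{lemma:well} also sharpen Theorem \ref{theo:well} for analytic potentials. It holds for every $\sigma \in (0,N^{-3}]$ and every $t_N = o(N/|\log\sigma|^{2d+1})$. Errors of size $N^{-K}$ thus give the collisional time up to a power of $\log N$. Errors as small as $\exp(-N^{\eps/(2d+2)})$ still give $N^{1-\eps}$.
\end{rem}

\section{Numerical schemes}\label{section:numerics}

Let $M = \T^d$ and $\kappa(p) = \frac12|p|^2$. Discretizing ${\cal A}_N$ by the trapezoidal rule with step size $0 < h \le 1$ yields the St\"ormer--Verlet scheme, see \cite{MarsdenWest}. With $p_i(n)$ the backward difference quotient, it reads $z_i(n+1) = S_{F_n}(z_i(n))$, where
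$$ S_F(x,p) = \big( x + hp + h^2F(x),\ p + hF(x) \big), \qquad F_n = -\nabla(U + V*\mu_N(n)). $$
For every Borel field $F$, the map $S_F$ is a composition of two shears and hence a volume preserving bijection. Here fast particles cause no loss. Moreover, the random errors may be replaced by a deterministic rounding of the field.

\subsubsection*{Statement of the main result}

\begin{theo}\label{theo:numerics}
\begin{enumerate}[(i)]
\item Let $K > 0$ and $0 < \eps < 1$, and add errors of size $\sigma \in [N^{-K},1]$ after every step. For large $N$, with probability at least $1 - \exp(-\frac18 N^{1-\eps/2})$,
$$ d_*(\mu_N(n),\cK(f_0)) \le N^{-\eps/4} \qquad \text{for all } n \le N^{1-\eps}. $$
\item Let $\sigma = 0$. Suppose instead that $F_n$ is selected, by any measurable rule, from a fixed list of at most $2^B$ Borel fields. Then for all $n$ and $r > 0$
$$ \PP\big( d_*(\mu_N(n),\cK(f_0)) > r \big) \le 3 \cdot 2^{nB} e^{-Nr^2/2}. $$
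\end{enumerate}
\end{theo}

Part (ii) needs no regularity of the interaction. It covers particle-mesh methods in which the field is interpolated from $J$ mesh values with $\beta$ bits each, provided the particle coordinates are updated exactly. Such a scheme respects the Casimir constraints for $o(N/(J\beta))$ steps, a number proportional to the number of particles per cell. This is consistent with the collision times measured by Hockney \cite{Hockney}. We make no assertion about the energy of the discrete scheme.

\subsubsection*{Proof of Theorem \ref{theo:numerics}}

\begin{proof}
(i) Proposition \ref{prop:key} uses only the form \eqref{eq:chain} of the dynamics, so it applies with $S_{F_n}$ in place of $T_{Z(n)}$. The possible fields $F_n$ form a bounded subset of $C^m(\T^d)$ for every $m$, and $\sup_X |S_F - S_{F'}| \le 2\sup|F - F'|$. As in Lemma \ref{lemma:codes}, we obtain a code for $(X,X^N)$ with $\Lambda \le N^{\eps/4}$. We conclude as in the proof of Theorem \ref{theo:chaos}(ii).

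(ii) Fix a sequence of $n$ fields from the list. The images of the initial states under the corresponding composition of maps $S_F$ are independent, with a common density in $\cK(f_0)$. Apply Lemma \ref{lemma:basic}(ii) and sum over the at most $2^{nB}$ sequences.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Austin} T.~Austin. The structure of low-complexity Gibbs measures on product spaces. {\em Ann.\ Probab.} 47 (2019).

\bibitem{Balescu} R.~Balescu. Irreversible processes in ionized gases. {\em Phys.\ Fluids} 3 (1960).

\bibitem{BraunHepp} W.~Braun, K.~Hepp. The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles. {\em Comm.\ Math.\ Phys.} 56 (1977).

\bibitem{CagliotiRousset} E.~Caglioti, F.~Rousset. Quasi-stationary states for particle systems in the mean-field limit. {\em J.\ Stat.\ Phys.} 129 (2007).

\bibitem{Chandrasekhar} S.~Chandrasekhar. {\em Principles of Stellar Dynamics}. University of Chicago Press, 1942.

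\bibitem{Dobrushin} R.~L.~Dobrushin. Vlasov equations. {\em Funct.\ Anal.\ Appl.} 13 (1979).

\bibitem{Duerinckx} M.~Duerinckx. On the size of chaos via Glauber calculus in the classical mean-field dynamics. {\em Comm.\ Math.\ Phys.} 382 (2021).

\bibitem{DuerinckxJabin} M.~Duerinckx, P.-E.~Jabin. A duality method for mean-field limits with singular interactions: The 2D Vlasov-Poisson equation and fluctuations. arXiv:2608.04104.

\bibitem{DuerinckxSaintRaymond} M.~Duerinckx, L.~Saint-Raymond. Lenard--Balescu correction to mean-field theory. {\em Probab.\ Math.\ Phys.} 2 (2021).

\bibitem{Dwork} C.~Dwork, V.~Feldman, M.~Hardt, T.~Pitassi, O.~Reingold, A.~Roth. Generalization in adaptive data analysis and holdout reuse. {\em Adv.\ Neural Inf.\ Process.\ Syst.} 28 (2015).

\bibitem{Gardner} C.~S.~Gardner. Bound on the energy available from a plasma. {\em Phys.\ Fluids} 6 (1963).

\bibitem{GladbachKepka} P.~Gladbach, B.~Kepka. Variational interacting particle systems and Vlasov equations. arXiv:2404.04350.

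\bibitem{HanKwanNguyen} D.~Han-Kwan, T.~T.~Nguyen. Instabilities in the mean field limit. arXiv:1601.03266.

\bibitem{Hockney} R.~W.~Hockney. Measurements of collision and heating times in a two-dimensional thermal computer plasma. {\em J.\ Comput.\ Phys.} 8 (1971).

\bibitem{KolmogorovTikhomirov} A.~N.~Kolmogorov, V.~M.~Tikhomirov. $\eps$-entropy and $\eps$-capacity of sets in function spaces. {\em Uspekhi Mat.\ Nauk} 14 (1959).

\bibitem{LemouMehatsRaphael} M.~Lemou, F.~M\'ehats, P.~Rapha\"el. Orbital stability of spherical galactic models. {\em Invent.\ Math.} 187 (2012).

\bibitem{Lenard} A.~Lenard. On Bogoliubov's kinetic equation for a spatially homogeneous plasma. {\em Ann.\ Physics} 10 (1960).

\bibitem{LyndenBell} D.~Lynden-Bell. Statistical mechanics of violent relaxation in stellar systems. {\em Mon.\ Not.\ R.\ Astron.\ Soc.} 136 (1967).

\bibitem{MarsdenWest} J.~E.~Marsden, M.~West. Discrete mechanics and variational integrators. {\em Acta Numer.} 10 (2001).

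\bibitem{vanderMeer} S.~van der Meer. Stochastic cooling and the accumulation of antiprotons. {\em Rev.\ Mod.\ Phys.} 57 (1985).

\bibitem{NamNguyen} P.~T.~Nam, T.~T.~Nguyen. Propagation of chaos with singular potentials: A weighted duality approach. arXiv:2611.25687.

\bibitem{Schmidt} B.~Schmidt. On the infinite particle limit in Lagrangian dynamics and convergence of optimal transportation meshfree methods. arXiv:1301.3335.

\bibitem{TouchetteLloyd} H.~Touchette, S.~Lloyd. Information-theoretic limits of control. {\em Phys.\ Rev.\ Lett.} 84 (2000).

\end{thebibliography}

\end{document}
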